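\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}
\newcommand{\frg}{\mathfrak{g}}
\newcommand{\frh}{\mathfrak{h}}
\newcommand{\frk}{\mathfrak{k}}
\newcommand{\frl}{\mathfrak{l}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\frt}{\mathfrak{t}}
\newcommand{\fru}{\mathfrak{u}}
\newcommand{\bbC}{\mathbb{C}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\bbH}{\mathbb{H}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\caL}{\mathcal{L}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\pr}[2]{\langle #1,#2^{\vee}\rangle}

\begin{document}

\title{A non-vanishing criterion for the discrete series of symmetric spaces}
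\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Oshima and Matsuki described the discrete series of a semisimple symmetric space $G/H$ by a list of modules, some of which are zero. For every linear $G$, we decide which members of the list are non-zero. The criterion consists of one inequality for each compact simple root and at most one further inequality. As an application, we prove that the discrete series of every exceptional symmetric space has multiplicity one.
\end{abstract}

\maketitle

\section{Introduction}

The discrete series of a semisimple symmetric space was constructed by Flensted-Jensen \cite{FJ} and by Oshima and Matsuki \cite{OM}. It consists of cohomologically induced modules in the fair range, and Vogan \cite{V} proved that each of them is irreducible or zero. To turn this into a classification, one has to know which of the modules are zero. Our first aim is to answer this question.

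Let $G$ be a connected real form of a simply connected complex semisimple group $G_{\bbC}$. Let $\sigma$ be an involution of $G$, let $H$ be an open subgroup of $G^{\sigma}$, and let $\theta$ be a Cartan involution commuting with $\sigma$. Put $K=G^{\theta}$. Real Lie algebras carry the subscript $0$. Write
$$
\frg=\frk\oplus\frp=\frh\oplus\frs
$$
for the eigenspace decompositions under $\theta$ and $\sigma$. Discrete series exist if and only if $\frk_0\cap\frs_0$ contains a maximal abelian subspace $\frt_0$ of $\frs_0$. We assume this, and put $T=\exp\frt_0$. We also assume that $\frg_0$ has no proper non-zero $\sigma$-stable ideal, since the general case is covered by a product of such spaces.

Let $\Sigma=\Sigma(\frg,\frt)$ be the restricted root system. For $\alpha\in\Sigma$, put
$$
m_\alpha^+=\dim(\frg_\alpha\cap\frk),\quad m_\alpha^-=\dim(\frg_\alpha\cap\frp),\quad m_\alpha=m_\alpha^++m_\alpha^-,\quad d_\alpha=m_\alpha+2m_{2\alpha}.
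$$
We call $\alpha$ \emph{compact} if $\frg_\alpha\subseteq\frk$. The roots with $m_\alpha^+>0$ form the restricted root system $\Sigma_c$ of $K/(K\cap H)$. Fix a positive system $\Sigma_c^+$. Each positive system $\Sigma^+\supseteq\Sigma_c^+$ defines a $\theta$-stable parabolic subalgebra $\frq=\frl+\fru$, with $L=Z_G(\frt_0)$. Denote by $\rho$, $\rho_c$, $\rho_n$ the half sums of the $\frt$-weights of $\fru$, $\fru\cap\frk$, $\fru\cap\frp$. Let $P(\Sigma^+)$ be the set of strictly dominant $\lambda\in i\frt_0^*$ such that
$$
\mu:=\lambda+\rho-2\rho_c
$$
is the differential of a character of $T/(T\cap H)$. By \cite{OM,V}, the discrete part of $L^2(G/H)$ is the completion of
\begin{equation}\label{OM}
\bigoplus_{\Sigma^+\supseteq\Sigma_c^+}\ \bigoplus_{\lambda\in P(\Sigma^+)}X(\Sigma^+,\lambda),\qquad X(\Sigma^+,\lambda):=A_{\frq}(\lambda-\rho).
\end{equation}

One family needs extra notation. Let $\bbF$ be $\bbR$, $\bbC$ or $\bbH$, and put $f=\dim_{\bbR}\bbF$. We call $G/H$ a \emph{hyperbolic Grassmannian} if it is locally isomorphic to
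$$
U(p,q;\bbF)/\big(U(r^+,r^-;\bbF)\times U(p-r^+,q-r^-;\bbF)\big),
$$
where $p'=p-2r^+\geq0$, $q'=q-2r^-\geq 0$ and $n'=p'+q'\geq1$. Then $\Sigma$ has type $B_r$ or $BC_r$, with $r=r^++r^-$. Choose coordinates so that the simple roots are $e_1-e_2,\dots,e_{r-1}-e_r,e_r$, and write $\lambda=\sum\lambda_ie_i$. The weights $\pm e_i$ of the defining representation lie either in its positive part or in its negative part. Put $\varepsilon_i=+1$ or $-1$ accordingly, and
$$
S_i=\varepsilon_i+\cdots+\varepsilon_r,\qquad S_{r+1}=0.
$$
The \emph{overflow index} is the largest $i$ with $S_i\notin[-p',q']$, if there is one.

\begin{thm}\label{thm-main}
Let $\lambda\in P(\Sigma^+)$. Then $X(\Sigma^+,\lambda)$ is non-zero if and only if the following conditions hold.
\begin{itemize}
\item[(a)] $\pr{\lambda}{\alpha}\geq d_\alpha$ for every compact simple root $\alpha$ of $\Sigma^+$.
\item[(b)] If $G/H$ is a hyperbolic Grassmannian with overflow index $i$, then $\pr{\lambda}{e_i}\geq d_{e_i}$. That is, $\lambda_i\geq fn'/2+f-1$.
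\item[(c)] Suppose that $\Sigma$ has type $F_4$ with short roots of multiplicity $8$, and number the simple roots along the diagram so that $\alpha_1,\alpha_2$ are long. If $\alpha_1$ is compact and $\frg_{\alpha_2},\frg_{\alpha_3}\subseteq\frp$, then $\pr{\lambda}{(\alpha_1+\alpha_2+\alpha_3)}\geq8$.
\end{itemize}
\end{thm}

\begin{rmk}
(a)\ The module is known to be non-zero when $\mu$ is $\Sigma_c^+$-dominant \cite{FJ}. Proposition \ref{prop-dom} shows that this construction gives the whole discrete series, except for hyperbolic Grassmannians and spaces of type EVII, EIX or FII.

\smallskip
\noindent(b)\ The closest earlier result is a necessary condition for non-vanishing due to Matsuki \cite{Ma}, stated in terms of sequences of orthogonal roots. To our knowledge, no proof of its sufficiency has been published. We do not use that condition, and we have not compared it term by term with Theorem \ref{thm-main}.

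\smallskip
\noindent(c)\ Kobayashi \cite{Ko92} treated the hyperbolic Grassmannians with $r^-=0$, allowing vector bundles. For $G=U(p,q)$, Trapa \cite{Tr} gave an algorithm that decides the vanishing of any weakly fair $A_\frq(\lambda)$; see also \cite{Du}.
\end{rmk}

Part of our method parallels Dong's non-vanishing criterion for Dirac cohomology \cite{D}. There a highest weight is lifted from a $\theta$-stable Levi subgroup, and it survives because it is dominant and integral: the good range gives dominance, and linearity of $G$ gives integrality. Here the good range is not available. In exchange, the integrality is stronger, since $\mu$ pairs \emph{evenly} with the coroots of $\Sigma_c$. So a pairing greater than $-2$ is already non-negative, and this gives dominance outside a short list of cases. In the remaining cases we lift from a larger Levi subgroup, or use the generic fibre of a moment map.

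Our second aim concerns multiplicities. Bien \cite{Bi} proved that the non-zero terms of \eqref{OM} are pairwise inequivalent, leaving aside certain exceptional spaces. The $K$-types found in the proof of Theorem \ref{thm-main} remove this restriction.

\begin{thm}\label{thm-mult}
Suppose that $G/H$ is not a hyperbolic Grassmannian. Then the non-zero terms of \eqref{OM} are pairwise inequivalent.
\end{thm}

Hyperbolic Grassmannians are classical spaces, so they are covered by \cite{Bi}. Thus the discrete series of every semisimple symmetric space of a linear group has multiplicity one.

Section \ref{sec-pre} recalls what we need about cohomological induction. Section \ref{sec-roots} determines when $\mu$ is dominant, and Section \ref{sec-hyp} treats hyperbolic Grassmannians. Theorems \ref{thm-main} and \ref{thm-mult} are proved in Sections \ref{sec-proof} and \ref{sec-mult}.

\section{Preliminaries}\label{sec-pre}

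We write $X=X(\Sigma^+,\lambda)$. The results of this section hold for every unitary character $\lambda-\rho$ of $L$ with $\lambda$ strictly dominant. They also apply to the Levi subgroups of $G$ containing $L$.

\subsection{Cohomological induction}

Highest weights of $K$-types are taken in a Cartan subalgebra of $\frk$ containing $\frt$, for a positive system compatible with $\Sigma_c^+$. Let $\rho_K$ be its half sum. A weight in $\frt^*$ is dominant exactly when it is $\Sigma_c^+$-dominant.

Let $\frq'=\frl'+\fru'$ be a parabolic subalgebra containing $\frq$, given by a set of simple roots of $\Sigma^+$. Put $S'=\dim(\fru'\cap\frk)$ and $Z=A_{\frq\cap\frl'}(\lambda-\rho)$, a module for $L'$.

\begin{thm}[{\cite[Chapters V, VIII, X, XI]{KV}}]\label{thm-KV}
\leavevmode
\begin{itemize}
\item[(i)] The derived functor modules defining $X$ vanish outside the middle degree, and $X\cong\caL_{S'}(Z)$.
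\item[(ii)] The highest weight $\nu$ of any $K$-type of $X$ is $\mu$ plus a weight of $S(\fru\cap\frp)$. The multiplicity of a $K$-type $\nu$ is
$$
\sum_w(-1)^{\ell(w)}\,\big[\,S(\fru\cap\frp)\otimes\bbC_\mu : E_{w(\nu+\rho_K)-\rho_K}\,\big].
$$
Here $E$ denotes an $L\cap K$-type, and $w$ runs over the minimal coset representatives of the Weyl group of $K$ modulo that of $L\cap K$.
\item[(iii)] If $Z$ has an $L'\cap K$-type $\tau$ such that $\tau+2\rho(\fru'\cap\frp)$ is dominant, then this $K$-type occurs in $X$. In particular, $\mu$ occurs in $X$ if it is dominant.
\item[(iv)] If $Z$ is non-zero and in the good range for $\frq'$, then $X\neq0$.
\item[(v)] If $Z$ is weakly good for $\frq'$ and $X\neq0$, then $X$ has a $K$-type of the kind described in {\rm (iii)}.
\end{itemize}
\end{thm}

Part (v) holds because the lowest $K$-types lie in the bottom layer \cite[Theorem 10.44]{KV}.

\subsection{Localization}

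Let $Q\subseteq G_\bbC$ be the parabolic subgroup with Lie algebra $\frq$, and put $Q_K=Q\cap K_\bbC$. Up to the usual conventions on duals, $X$ is the space of global sections of a twisted $\mathcal D$-module $\mathcal M$ on $G_\bbC/Q$, and the higher cohomology of $\mathcal M$ vanishes \cite{Bi,Ch93}. The module $\mathcal M$ is the direct image of a line bundle on the closed orbit $K_\bbC/Q_K$. Its filtration by normal order has graded pieces which are vector bundles on that orbit.

\begin{lemma}\label{lemma-raise}
Let $\xi\in\frt^*$ be the highest weight of a finite-dimensional $G_\bbC$-module whose highest weight line is stable under $Q$. If $A_\frq(\lambda-\rho)\neq0$, then $A_\frq(\lambda+\xi-\rho)\neq0$.
\end{lemma}
\begin{proof}
The line bundle $\caO(\xi)$ has a section which does not vanish identically on $K_\bbC/Q_K$. Multiplication by it is injective on the graded pieces of $\mathcal M$. So it embeds $\Gamma(\mathcal M)$ into $\Gamma(\mathcal M\otimes\caO(\xi))$.
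\end{proof}

The conormal bundle of the closed orbit is $Y=K_\bbC\times_{Q_K}(\fru\cap\frp)$. It maps properly onto the closure of a nilpotent $K_\bbC$-orbit $O\subset\frp$. Let $F\subseteq K_\bbC/Q_K$ be the fibre over a point of $O$, and let $\caO(\mu)$ be the line bundle defined by $\mu$.

\begin{lemma}\label{lemma-fibre}
$X\neq0$ if and only if $\chi(F,\caO(\mu))\neq0$.
\end{lemma}
\begin{proof}
The associated graded module of $\mathcal M$ is the pull-back of $\caO(\mu)$ to $Y$. Generic ranks along $O$ are additive in the spectral sequence from $H^*(\operatorname{gr}\mathcal M)$ to $H^*(\mathcal M)$. So $\chi(F,\caO(\mu))$ is the multiplicity of $O$ in the associated cycle of $X$. This is the formula of Borho--Brylinski \cite{BB} and Chang \cite{Ch94}. If $X\neq0$, then its associated variety is $\overline O$ by \cite[Lemma 2.7]{Ko98}, and the multiplicity is positive.
\end{proof}

\section{The root system $\Sigma(\frg,\frt)$}\label{sec-roots}

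From now on $\lambda\in P(\Sigma^+)$.

\begin{lemma}\label{lemma-int}
We have $\pr{\mu}{\alpha}\in\bbZ$ for $\alpha\in\Sigma$, and $\pr{\mu}{\alpha}\in2\bbZ$ for $\alpha\in\Sigma_c$. Moreover, $\pr{\lambda}{\alpha}$ is a positive integer for every simple root $\alpha$.
\end{lemma}
\begin{proof}
Since $G\subset G_\bbC$, each restricted coroot is a cocharacter of $T$. For $\alpha\in\Sigma_c$, the element $\exp(\pi i\alpha^\vee)$ lies in $(K\cap H)_0$; see \cite[Chapter V, Theorem 4.1]{He84}. This gives the first two claims. The last follows because $\pr{\rho}{\alpha}=d_\alpha$ for simple $\alpha$, and $2\rho_c$ is a sum of roots.
\end{proof}

If $\frg$ is not simple, then $\sigma$ exchanges its two factors. Indeed, otherwise $\frs_0$ would be a complex vector space, and $\frt_0$ would not be maximal abelian in it. In this case $\Sigma$ is reduced and every multiplicity is $2$. For simple $\frg$, the multiplicities depend only on the pair $(\frg,\frh)$, and are as follows \cite[Chapter X]{He78}. For the types $B$, $C$ and $BC$, we list the multiplicities of $e_i\pm e_j$, $e_i$, $2e_i$, and zero entries are allowed.

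\begin{center}
\begin{tabular}{l|l||l|l}
type & multiplicities & type & multiplicities\\
\hline
AI, CI, EI, EV, & all $1$ & EII, EVI, EIX & $F_4$: long $1$,\\
\quad EVIII, FI, G & & & \quad short $2$, $4$, $8$ respectively\\
AII & $A_r$: $4$ & EIII & $BC_2$: $(6,8,1)$\\
AIII & $(2,2n',1)$ & EIV & $A_2$: $8$\\
BDI & $(1,n',0)$ & EVII & $C_3$: $(8,0,1)$\\
CII & $(4,4n',3)$ & FII & $BC_1$: $(-,8,7)$\\
DIII & $(4,0,1)$ or $(4,4,1)$ & &
\end{tabular}
\end{center}

The system $\Sigma_c$ with the multiplicities $m^+$ also comes from a symmetric pair. So its irreducible factors appear in this table, or have all multiplicities $2$. The Weyl group of $\Sigma_c$ preserves the function $m^+$.

\begin{lemma}\label{lemma-classical}
Suppose that the type is AIII, BDI or CII with $n'\geq1$, and that $G/H$ is not a hyperbolic Grassmannian. Then $m^+_{e_i}=m^-_{e_i}$ and $m^+_{2e_i}\leq1$ for all $i$.
\end{lemma}
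\begin{proof}
Let $V=V_0\oplus\bigoplus_iV_{\pm e_i}$ be the weight decomposition of the defining representation. Then $\sigma$ is conjugation by an involution $s$ which is trivial on $V_0\neq0$ and exchanges $V_{e_i}$ with $V_{-e_i}$.

If the type is AIII and $\theta$ is outer, then $\theta$ exchanges the summands $\operatorname{Hom}(V_0,V_{e_i})$ and $\operatorname{Hom}(V_{-e_i},V_0)$ of $\frg_{e_i}$, and we are done. Otherwise, since $\theta$ fixes $\frt$, it is conjugation by an element $z$ preserving each weight space. In types BDI and CII, $z$ is an isometry and $z^2=\pm1$. In type AIII we may arrange $z^2=1$. The elements $z$ and $s$ commute up to a scalar, and their action on $V_0$ shows that they commute. In type CII it follows that $z$ preserves the symplectic form $(x,y)\mapsto\omega(x,sy)$ on the plane $V_{e_i}$, where $\omega$ is the form on $V$.

If $z^2=1$, then $z$ acts on $V_{e_i}\oplus V_{-e_i}$ by a sign, and $G/H$ is a hyperbolic Grassmannian. So $z^2=-1$. Then its two eigenvalues occur equally often on $V_0$, which gives $m^+_{e_i}=m^-_{e_i}$. In type CII, both eigenvalues occur on $V_{e_i}$, so $\frg_{2e_i}=S^2V_{e_i}$ meets $\frk$ in a line.
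\end{proof}

\begin{lemma}\label{lemma-eight}
Suppose that the type is EIV, EVII or EIX, and that $m_\gamma^+\geq6$ for some root $\gamma$. Then every root space lies in $\frk$ or in $\frp$.
\end{lemma}
\begin{proof}
Choose $\gamma'$ so that $\gamma,\gamma',\gamma+\gamma'$ form a system of type $A_2$. The algebra $[\frl,\frl]=\mathfrak{so}(8)$ acts on these three root spaces by its three $8$-dimensional representations. On $\frg_\gamma$, the involution $\theta$ preserves the invariant form $B(x,\sigma y)$, where $B$ is the Killing form.

If $m_\gamma^+=7$, then $\theta$ induces an automorphism of $\mathfrak{so}(8)$ exchanging the other two representations. This is impossible, since $\theta$ preserves each root space. If $m_\gamma^+=6$, then $\theta$ has two eigenspaces of dimension $4$ on each of the other two root spaces. Hence $\gamma'\in\Sigma_c$, and $s_{\gamma'}$ sends $\gamma$ to $\gamma+\gamma'$, although their values of $m^+$ are $6$ and $4$. So $m_\gamma^+=8$. Then $\theta$ centralizes $\mathfrak{so}(8)$, and by Schur's lemma it is a scalar on each root space.
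\end{proof}

We say that $(\Sigma^+,\lambda)$ is \emph{critical} if the type is EVII or EIX, and the adjacent simple roots $\alpha$ (short) and $\beta$ (long) satisfy
\begin{equation}\label{critical}
\frg_\alpha,\ \frg_\beta\subseteq\frp,\qquad \pr{\lambda}{\alpha}=2,\qquad\pr{\lambda}{\beta}=1.
\end{equation}
In that case every root space lies in $\frk$ or in $\frp$, by the last step of the proof above, and $\alpha+\beta$ is a simple root of $\Sigma_c^+$.

\begin{prop}\label{prop-dom}
Assume condition {\rm(a)} of Theorem \ref{thm-main}. Suppose that $G/H$ is neither a hyperbolic Grassmannian nor of type FII. If $(\Sigma^+,\lambda)$ is not critical, then $\mu$ is dominant. If it is critical, then $\pr{\mu}{(\alpha+\beta)}=-2$, and every other simple root $\gamma$ of $\Sigma_c^+$ is either simple in $\Sigma^+$ or satisfies $\pr{\mu}{\gamma}\geq2$.
\end{prop}
\begin{proof}
Let $\gamma$ be a simple root of $\Sigma_c^+$, and put $d_\gamma^+=m_\gamma^++2m_{2\gamma}^+$. Then
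\begin{equation}\label{mu-gamma}
\pr{\mu}{\gamma}=\pr{\lambda+\rho}{\gamma}-2d_\gamma^+ .
\end{equation}
For a compact simple root of $\Sigma^+$, this equals $\pr{\lambda}{\gamma}-d_\gamma$, which is non-negative by (a).

Suppose that $\pr{\mu}{\gamma}<0$. Then $\gamma$ is not a compact simple root of $\Sigma^+$, and $\pr{\mu}{\gamma}\leq-2$ by Lemma \ref{lemma-int}. Therefore
\begin{equation}\label{bad}
d_\gamma\leq\pr{\rho}{\gamma}<2d_\gamma^+-2 .
\end{equation}
We go through the table.

\emph{Roots with $2\gamma\notin\Sigma$ and $m_\gamma\leq4$.} By \eqref{bad}, $m_\gamma^+=m_\gamma\in\{3,4\}$. So $\gamma$ is compact, and hence not simple in $\Sigma^+$. The table then gives $\pr{\rho}{\gamma}\geq m_\gamma+2\geq 2m_\gamma-2$, contradicting \eqref{bad}.

\emph{The roots $e_i$ in types AIII, BDI, CII.} Lemma \ref{lemma-classical} gives $2d_\gamma^+-2\leq d_\gamma$, a contradiction.

\emph{The roots $e_i$ in type DIII.} Here $2d_\gamma^+-2\leq10$, while $\pr{\rho}{e_i}\geq14$ for $i<r$. So $\gamma=e_r$. It is not compact, and \eqref{bad} forces $m_\gamma^+=3$ and $m_{2\gamma}^+=1$. Then $\pr{\mu}{\gamma}=\pr{\lambda}{\gamma}-4>-4$. But this number is divisible by $4$, by Lemma \ref{lemma-int} for $2\gamma$. So it is not negative.

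\emph{Type EIII.} Here $\rho=11e_1+5e_2$, so \eqref{bad} excludes $e_1+e_2$ and $e_1$. The algebra $[\frl,\frl]=\mathfrak{sl}(4)=\mathfrak{so}(6)$ acts on $\frg_{e_1\pm e_2}$ by $\wedge^2\bbC^4$, and on $\frg_{e_i}$ by $\bbC^4\oplus(\bbC^4)^*$.

If $\gamma=e_1-e_2$, then $m_\gamma^+=5$. So $\theta$ induces an outer automorphism of $\mathfrak{so}(6)$, and $m_{e_i}^+=4$. Thus $\Sigma_c$ has type $B_2$ or $BC_2$, with $m^+_{e_1\pm e_2}=5$ and $m^+_{e_i}=4$. No such system is in the table.

If $\gamma=e_2$, consider the Levi subalgebra of $\gamma$. It has type AIII with $n'=4$. By Lemma \ref{lemma-classical} and \eqref{bad}, it gives a hyperbolic Grassmannian, and we may take its sign $\varepsilon$ to be $+1$. Then $\pr{\mu}{\gamma}=\pr{\lambda}{\gamma}+6-4p'$, and this is divisible by $4$. It is negative and $\gamma$ is not compact, so $p'=3$. Thus $\theta$ acts on $\mathfrak{sl}(4)$ through $\operatorname{diag}(1,1,1,-1)$, and $m^+_{e_1\pm e_2}=3$. Then $\Sigma_c$ has type $BC_2$ with middle multiplicity $3$, which is not in the table either.

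\emph{Roots of multiplicity $8$ in types EIV, EVII, EIX.} By \eqref{bad} and Lemma \ref{lemma-eight}, $m_\gamma^+=8$, and all root spaces lie in $\frk$ or $\frp$. Write $\gamma$ in terms of the simple roots of $\Sigma^+$. Let $c\geq1$ be the sum of the coefficients of those of multiplicity $8$, and let $c'$ be the sum of the other coefficients. By Lemma \ref{lemma-int},
\begin{equation}\label{nine}
\pr{\lambda+\rho}{\gamma}\geq9c+4c'.
\end{equation}
The left side is at most $14$ and $\gamma$ is not simple in $\Sigma^+$. So $c=c'=1$, that is, $\gamma=\alpha+\beta$. As $\gamma$ is simple in $\Sigma_c^+$, both $\frg_\alpha$ and $\frg_\beta$ lie in $\frp$. Now
$$
\pr{\mu}{\gamma}=\pr{\lambda}{\alpha}+2\pr{\lambda}{\beta}-6 .
$$
This is even and negative only in the case \eqref{critical}, where it equals $-2$.

Finally, let the data be critical, and let $\gamma\neq\alpha+\beta$ be simple in $\Sigma_c^+$ but not in $\Sigma^+$. If $\gamma$ is short, then \eqref{mu-gamma} and \eqref{nine} give $\pr{\mu}{\gamma}\geq17-16$. If it is long, then $\pr{\mu}{\gamma}\geq4-2$. By evenness, $\pr{\mu}{\gamma}\geq2$ in both cases.
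\end{proof}

\section{Hyperbolic Grassmannians}\label{sec-hyp}

Let $V$ be the complex defining representation, with weight spaces $V_0$ and $V_{\pm e_i}$. The space $V_{e_i}$ is a line for $\bbF=\bbR,\bbC$ and a plane for $\bbF=\bbH$. The roots $e_i\pm e_j$ are compact exactly when $\varepsilon_i=\varepsilon_j$, and the roots $2e_i$ are compact. Also $m^+_{e_i}-m^-_{e_i}=f\varepsilon_i(p'-q')$. Hence the coordinates of $\mu$ are
\begin{equation}\label{mu-i}
\mu_i=\lambda_i-\tfrac f2\,\varepsilon_i\,(p'-q'+2S_{i+1})-(f-1).
\end{equation}
For $\bbF=\bbC,\bbH$ they are even, by Lemma \ref{lemma-int}. In the standard coordinates of $\frg$, the infinitesimal character of $X$ consists of the following entries.

\begin{center}
\begin{tabular}{c|c|c}
$\bbF$ & entries from the index $i$ & largest entry from $V_0$\\
\hline
$\bbR$ & $\lambda_i$ & $n'/2-1$\\
$\bbC$ & $\pm\lambda_i/2$ & $(n'-1)/2$\\
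$\bbH$ & $(\lambda_i\pm1)/2$ & $n'$
\end{tabular}
\end{center}

Condition (a) includes $\lambda_j-\lambda_{j+1}\geq f$ whenever $\varepsilon_j=\varepsilon_{j+1}$. Suppose that $i$ is the overflow index. By symmetry we may assume $\varepsilon_i=+1$. Then
\begin{equation}\label{overflow}
S_{i+1}=q',\qquad \varepsilon_{i+1}=+1\ \text{ if } i<r,\qquad \mu_i=\lambda_i-(fn'/2+f-1).
\end{equation}
So condition (b) says that $\mu_i\geq0$.

\begin{prop}\label{prop-zero}
If {\rm(a)} holds and {\rm(b)} fails, then $X=0$.
\end{prop}
\begin{proof}
By Theorem \ref{thm-KV}(i), we may pass to the Levi subgroup whose simple roots involve only $e_i,\dots,e_r$. So assume $i=1$. By Lemma \ref{lemma-raise}, it is enough to prove the vanishing after increasing $\lambda_1$, in steps of $1$ for $\bbF=\bbR$ and of $2$ otherwise. So assume that $-1\leq\mu_1<0$ for $\bbF=\bbR$, and that $\mu_1=-2$ for $\bbF=\bbC,\bbH$.

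Let $\frq'$ be the parabolic subalgebra defined by $e_1$. By \eqref{overflow} and the table, $Z$ is now weakly good for $\frq'$. Consider any weight $\tau+2\rho(\fru'\cap\frp)$ as in Theorem \ref{thm-KV}(iii), and its component in the factor $U(p;\bbF)$ of $K$. Note that $p=q+n'+2\geq3$. For $\bbF=\bbR$ or $\bbH$, the first coordinate of this component is negative. For $\bbF=\bbC$, the first coordinate is $-1$ and the last is $1$. In no case is the weight dominant, so $X=0$ by Theorem \ref{thm-KV}(v).
\end{proof}

For $1\leq k\leq r$, let $\frq^{(k)}$ be the parabolic subalgebra defined by $e_1+\cdots+e_k$. The corresponding module $Z$ has the form $Z_A\boxtimes Z'$. Here $Z'$ belongs to the hyperbolic Grassmannian with the indices $k+1,\dots,r$, and $Z_A$ belongs to the factor of type $A$ with the roots $e_a-e_b$, $a,b\leq k$. For $\bbF=\bbC$, this factor consists of two unitary groups.

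\begin{lemma}\label{lemma-A}
If {\rm(a)} holds, then $Z_A\neq0$.
\end{lemma}
\begin{proof}
Let $e_a-e_b$, with $a<b$, be a simple root of the compact positive system of this factor. By \eqref{mu-gamma}, its coroot pairs with the bottom layer weight to give $\lambda_a-\lambda_b+f(b-a)-2f$. This is non-negative by (a) if $b=a+1$, and it is positive if $b\geq a+2$. Apply Theorem \ref{thm-KV}(iii).
\end{proof}

\begin{prop}\label{prop-nonzero}
If {\rm(a)} and {\rm(b)} hold, then $X\neq0$.
\end{prop}
\begin{proof}
\emph{Step 1: there is no overflow index.} Put $W=V_{e_1}\oplus\cdots\oplus V_{e_r}$, and write $\frq^{(r)}=\frl'+\fru'$. Let $N$ be a generic element of $\fru\cap\frp\cap\frl'$. We claim that a generic element of $\fru\cap\frp$ determines $\frq^{(r)}$.

The signed Young diagram of $N|_W$ is given by the following rule \cite[Lemma 5.6]{Tr}. For $j=1,\dots,r$ in turn, append the sign $\varepsilon_j$ to the longest row ending in $-\varepsilon_j$, or start a new row if there is none. For $\bbF=\bbH$, every row occurs twice. The last sign of a row is the sign of a generator of the corresponding Jordan block.

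At each step, the number of rows ending in $+$ goes up by one if $\varepsilon_j=+1$. Otherwise it goes down by one, unless it is already zero. So at the end there are $\max_jS_j\leq q'$ rows ending in $+$. Likewise there are $\max_j(-S_j)\leq p'$ rows ending in $-$. Both numbers are doubled for $\bbF=\bbH$.

Let $w_1,w_2,\dots$ be generators of the Jordan blocks, and let $a_1\geq a_2\geq\cdots$ be the block sizes. By the count just made, we can choose independent vectors $v_j\in V_0$ with $v_j$ of the sign opposite to that of $w_j$. For $\bbF=\bbR$ we take them orthonormal. For $\bbF=\bbH$ we take mutually orthogonal symplectic pairs, one for each doubled row. Let $\phi\colon V_0\to W$ send $v_j$ to $w_j$ and vanish on the orthogonal complement of the $v_j$. Let $\phi^*$ be its adjoint, and put
$$
e=N+\phi-\phi^*\in\fru\cap\frp .
$$
For $\bbF=\bbC$ we use the element constructed for $\bbF=\bbR$, regarded as an element of $\mathfrak{sl}(V)$. Its components in the two factors of type $A$ are transposes of each other up to sign, so both are generic.

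The Jordan blocks of $e$ have the sizes $2a_1+1,2a_2+1,\dots$, followed by blocks of size one. The last $a_j$ vectors of the $j$-th block lie in $W$, and the middle vector lies in $V_0$. Therefore $\frq^{(r)}$ is the stabilizer of the subspaces $V_{\geq1}\subseteq V_{\geq0}$ in the Jacobson--Morozov filtration of $e$.

Let $O_N$ be the complex adjoint orbit of $N$ in $\frl'$. The partition of $e$ is that of the orbit induced from $O_N$ \cite[Sections 7.2 and 7.3]{CM}. The induced orbit meets $O_N+\fru'$ in a dense open set, which is a single orbit of the parabolic subgroup with Lie algebra $\frq^{(r)}$ \cite{LS}. This set contains $e$, so it contains a dense open subset of $\fru\cap\frp$. Hence $\frq^{(r)}$ is recovered in the same way from every generic element of $\fru\cap\frp$. The claim follows.

By the claim, the map sending a point of $F$ to the corresponding conjugate of $\frq^{(r)}$ is constant on a dense subset of $F$, and hence on $F$. So $F$ is the generic fibre $F_A$ attached to $Z_A$. The bottom layer weights of $X$ and $Z_A$ differ by a character of $L'\cap K$, so they define isomorphic line bundles on $F_A$. By Lemmas \ref{lemma-A} and \ref{lemma-fibre}, we get $\chi(F,\caO(\mu))\neq0$. Thus $X\neq0$.

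\emph{Step 2: the overflow index is $i$.} Use $\frq^{(i)}$. The factor $Z_A$ is non-zero by Lemma \ref{lemma-A}. The indices $i+1,\dots,r$ have no overflow, so $Z'\neq0$ by Step 1; if $i=r$, then $Z'$ is one-dimensional. Condition (b) says that the entries from the index $i$ exceed, in absolute value, those from $V_0$. If $i<r$, then \eqref{overflow} and (a) give $\lambda_i-\lambda_{i+1}\geq f$. So they also exceed the entries from the later indices. Thus $Z_A\boxtimes Z'$ is in the good range, and $X\neq0$ by Theorem \ref{thm-KV}(iv).
\end{proof}

\begin{example}
Let $G/H=SO_0(14,3)/(SO_0(2,1)\times SO_0(12,2))$, so that $(p',q')=(10,1)$. Take $\lambda=(\frac52,\frac32,\frac12)$. For the signs $(+,+,-)$, we have $(S_1,S_2,S_3)=(1,0,-1)$, and there is no overflow. So $X\neq0$, although $\mu=(-2,-2,5)$ is not dominant. For the signs $(-,+,+)$, the overflow index is $2$, and $X=0$ because $\lambda_2<\frac{11}{2}$. \hfill\qed
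\end{example}

\section{Proof of the non-vanishing criterion}\label{sec-proof}

\begin{lemma}\label{lemma-critical}
Suppose that $(\Sigma^+,\lambda)$ is critical, and that {\rm(a)} and {\rm(c)} hold. Then $X$ contains the $K$-type with highest weight $\mu+\beta$.
\end{lemma}
\begin{proof}
We first check that $\mu+\beta$ is dominant. Its pairing with $(\alpha+\beta)^\vee$ is $-2+2=0$. Since $\pr{\beta}{\gamma}\geq-2$ for every root $\gamma$, Proposition \ref{prop-dom} leaves only the compact simple roots of $\Sigma^+$. By (a), these cause no difficulty unless they are adjacent to $\beta$. The only remaining case is $\gamma=\alpha_1$ in type EIX, where $\beta=\alpha_2$ and $\alpha=\alpha_3$. Then
$$
\pr{\lambda}{(\alpha_1+\alpha_2+\alpha_3)}=2\pr{\lambda}{\alpha_1}+4 ,
$$
so (c) gives $\pr{\lambda}{\alpha_1}\geq2$. Hence $\pr{\mu+\beta}{\alpha_1}=\pr{\lambda}{\alpha_1}-2\geq0$.

Now let $\frl'$ be the Levi subalgebra with the simple roots $\beta=e_1-e_2$ and $\alpha=e_2$. The root $e_1$ is compact, while the root spaces of $e_2$ and $e_1\pm e_2$ lie in $\frp$. Apply Theorem \ref{thm-KV}(ii) to $Z$ and the weight $\tau=\mu+\beta-2\rho(\fru'\cap\frp)$. A term of the sum can be non-zero only if $\beta-ke_1$ is a sum of the roots $e_2$, $e_1\pm e_2$, where $k=0$ for $w=1$ and $k>0$ otherwise. This happens only for $k=0$, with $\beta$ as the only summand. Since $\dim\frg_\beta=1$, the weight $\tau$ occurs once in $Z$. Theorem \ref{thm-KV}(iii) finishes the proof.
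\end{proof}

\noindent\emph{Proof of Theorem \ref{thm-main}.}
Suppose that (a) fails at a compact simple root $\alpha$. Let $\frl'$ be the Levi subalgebra of $\alpha$. Then $\fru\cap\frl'\cap\frp=0$, so by Theorem \ref{thm-KV}(ii) the only possible highest weight in $Z$ is $\mu-2\rho(\fru'\cap\frp)$. Its pairing with $\alpha^\vee$ is $\pr{\lambda}{\alpha}-d_\alpha<0$. Hence $Z=0$ and $X=0$.

Assume (a) from now on. For hyperbolic Grassmannians, the theorem follows from Propositions \ref{prop-zero} and \ref{prop-nonzero}.

Suppose that (c) fails. The Levi subalgebra of $\alpha_1,\alpha_2,\alpha_3$ has derived algebra $\mathfrak{so}(12,2)$. It gives a hyperbolic Grassmannian with $(p',q')=(8,0)$ and the signs $(+,+,-)$. The overflow index is $1$, and $e_1=\alpha_1+\alpha_2+\alpha_3$. So $Z=0$ by Proposition \ref{prop-zero}, and $X=0$.

It remains to prove that $X\neq0$ when (a) and (c) hold and $G/H$ is not a hyperbolic Grassmannian. Outside type FII, this follows from Proposition \ref{prop-dom}, Theorem \ref{thm-KV}(iii) and Lemma \ref{lemma-critical}.

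In type FII, let $\alpha$ be the simple root. If it is compact, then $\mu$ is dominant by (a). Otherwise, choose $e\in\frg_\alpha\cap\frp$ with $B(e,\sigma e)\neq0$. Then $e$ and a multiple of $\sigma e$ lie in an $\mathfrak{sl}_2$-triple with neutral element $\alpha^\vee$. The grading by $\alpha^\vee$ is even, and its non-negative part is $\frq$. So $Q\cdot e$ is open in $\fru$, and $\frq$ is the Jacobson--Morozov parabolic subalgebra of every element of this orbit. Hence $F$ is a point, and $X\neq0$ by Lemma \ref{lemma-fibre}. \hfill\qed

\section{Multiplicity one}\label{sec-mult}

\noindent\emph{Proof of Theorem \ref{thm-mult}.}
In type FII, $K$ is semisimple, so $\Sigma_c$ is not empty and there is only one $\Sigma^+$. The eigenvalue of the Casimir operator determines $\|\lambda\|$, and hence $\lambda$.

Consider any other type, and let $X=X(\Sigma^+,\lambda)\neq0$. Let $\Xi$ be the set of vectors $\nu|_\frt+2\rho_c$, where $\nu$ runs over the highest weights of the $K$-types of $X$. Since $\Sigma_c^+$ is fixed, $\Xi$ depends only on the equivalence class of $X$. By Theorem \ref{thm-KV}(ii), every element of $\Xi$ has the form $\lambda+\rho+\kappa$, where $\kappa$ is a sum of simple roots of $\Sigma^+$.

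If $(\Sigma^+,\lambda)$ is not critical, then $\mu$ occurs in $X$, by Theorem \ref{thm-main} and Proposition \ref{prop-dom}. So $\xi:=\lambda+\rho$ lies in $\Xi$. It is strictly dominant for $\Sigma^+$, and therefore it is the unique shortest element of $\Xi$.

If $(\Sigma^+,\lambda)$ is critical, then $\xi:=\lambda+\rho+\beta$ lies in $\Xi$ by Lemma \ref{lemma-critical}. It is again strictly dominant: $\pr{\xi}{\alpha}=8$, and its pairing with a long simple coroot is at least $1$. For any element of $\Xi$, dominance of $\mu+\kappa$ gives $\pr{\kappa}{(\alpha+\beta)}\geq2$. The only simple root that pairs positively with $(\alpha+\beta)^\vee$ is $\beta$. So $\kappa$ involves $\beta$, and $\xi$ is once more the unique shortest element of $\Xi$.

Thus $X$ determines $\xi$, and $\xi$ determines $\Sigma^+$ as the positive system making it dominant. In types EVII and EIX, we have $\pr{\xi}{\alpha}=8$ in the critical case and $\pr{\xi}{\alpha}=\pr{\lambda}{\alpha}+8\geq9$ otherwise. So $\xi$ also tells us which case occurs, and it determines $\lambda$. \hfill\qed

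\end{document}
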